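\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\qv}{\mathbf{q}}
\newcommand{\Ub}{\mathbf{U}}
\newcommand{\Vb}{\mathbf{V}}
\newcommand{\Qv}{\mathbf{Q}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Hfr}{\mathfrak{H}}
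\newcommand{\Dfr}{\mathfrak{D}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Inverse scattering and global linearization]{Inverse scattering and global linearization for the half-wave maps equation at the energy regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the inverse scattering problem for the half-wave maps equation on the line in $H^{1/2}_\bullet$, with no spectral assumption. We construct a bijection from the maps with a given background onto the set of all square-summable families of solitary waves with distinct speeds. It preserves the $L^2$ norm and the energy, and it turns the flow into free translation. Every such family, finite or infinite, is therefore the asymptotic state of exactly one solution. On the circle we construct a nonlinear Fourier transform on the whole energy space, determine its range, and show that it linearizes the flow and yields action--angle variables. As an application, the Sobolev norms above the energy tend to infinity for generic smooth data on the line.

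On the line, the soliton parameters define an unbounded infinite matrix with uncontrolled small denominators. The main step is a vanishing lemma which shows that this matrix has only one maximal dissipative extension. On the circle, we use two interlacing Toeplitz operators and a trace argument. The results on the line for the inverse problem hold for all complex Grassmannian targets.
\end{abstract}

\maketitle

\section{Introduction}

We consider the half-wave maps equation
\begin{align}\label{HWM}\tag{HWM}
\partial_t\uu=\uu\times|D|\uu,\qquad \uu(t,x)\in\Ss^2,
\end{align}
for $x\in\R$ or $x\in\T=\R/2\pi\mathbb Z$. It was introduced in \cite{LS,ZS} and is Hamiltonian, with the scale-invariant energy $E(\uu)=\frac12\int\uu\cdot|D|\uu\,dx$. Let $\Ub=\uu\cdot\boldsymbol\sigma$, where $\boldsymbol\sigma$ is the vector of Pauli matrices, and let $\Pi_+$ be the projection onto the Hardy space $L^2_+$. The Toeplitz operator
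\[
T_\Ub f=\Pi_+(\Ub f)
\]
is a Lax operator for \eqref{HWM} \cite{GL18,GL25}. Its discrete spectrum lies in $(-1,1)$, and it is finite exactly when $\uu$ is rational.

The solitary waves $\qv(x-vt)$ of finite energy were classified by Lenzmann and Schikorra \cite{LS}. A nonconstant one has $|v|<1$, is given by a Blaschke product of some degree $m\geq1$, and has energy $\pi m(1-v^2)$. Those with $m=1$ are the ground states. Rational multi-solitons were studied in \cite{BKL,Ma,Oh}. G\'erard and Lenzmann \cite{GL25} proved that rational solutions are global, and that they split into ground states when the discrete spectrum is simple. On the circle, they constructed the flow in $H^{1/2}$ and proved that its orbits are almost periodic \cite{GL26}. On the line, Tang and Tian constructed the flow $\Phi_t$ on $H^{1/2}_\bullet=\{\text{constants}\}\oplus H^{1/2}$ and obtained the following result.

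\begin{proposition}[Tang and Tian \cite{TT}]
Let $\uu_0\in H^{1/2}_\bullet(\R;\Ss^2)$ be non-rational. If the discrete eigenvalues $v_n$ of $T_{\Ub_0}$ are simple and $\sum\sqrt{1-v_n^2}<\infty$, then $\Phi_t(\uu_0)$ is asymptotic, as $t\to\pm\infty$, to a superposition of ground states with speeds $v_n$.
\end{proposition}

These results go from the solution to its spectral data. Three questions in the other direction remain. Which families of solitons occur? Do the solitons determine the solution? Is there a global system of coordinates in which the flow is linear? The examples with infinitely many solitons in \cite{TT} are obtained by successive small perturbations, so their parameters cannot be prescribed. We answer all three questions.

We first recall what is known for related equations. On the circle, nonlinear Fourier transforms were constructed by G\'erard and Grellier for the cubic Szeg\H{o} equation \cite{GG12,GG17} and by G\'erard and Kappeler for the Benjamin--Ono equation \cite{GK}. On the line, the inverse problem in finite rank was solved in \cite{Po,GP} for the former and in \cite{Su} for the latter. Benjamin--Ono solutions with infinitely many solitons are studied in \cite{GaG}, and the range of their parameters in \cite{PT}. To our knowledge, no inverse theory of infinite rank was available for \eqref{HWM}.

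On the line, the soliton parameters determine the matrix of the position operator $X^*$ in an eigenbasis of $T_\Ub$. It is a matrix of Calogero--Moser type, with denominators $v_n-v_m$. The speeds accumulate at $\pm1$, their gaps are arbitrary, and the widths may be unbounded. Such a matrix could have many maximal dissipative extensions, as in an indeterminate moment problem. We exclude this by testing a deficiency vector $f$ against $(1-T_\Ub^2)f$. For existence we use a finite-dimensional realization, in the spirit of \cite{MPT}, and pass to the limit in an intertwining relation, as is done for the flow in \cite{GL26,TT}. A Sylvester equation then shows that no part of a soliton is lost in the limit.

On the circle, we write the shift on $L^2_+(\T;\C^2)$ as the square of a shift of multiplicity one. This produces two interlacing operators. The description by interlacing eigenvalues and Blaschke products is modeled on \cite{GG17}, and the abstract reconstruction on \cite{GPT}. Here the sphere constraint enters through a determinant identity.

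We use the following conventions. Inner products are linear in the first variable, matrices carry the Frobenius norm, and $\|\cdot\|_{\mathfrak S_2}$ is the Hilbert--Schmidt norm. On $\R$ we put $\widehat f(\xi)=\int\eu^{-\ii x\xi}f\,dx$ and $\|f\|_{H^{1/2}}^2=\|f\|_{L^2}^2+\||D|^{1/2}f\|_{L^2}^2$. On $\T$ the space $L^2_+$ carries the normalized measure.

We now state the results, beginning with the line. Fix $\uu_\infty\in\Ss^2$ and let $\mathcal E$ be the set of sphere-valued maps in $\uu_\infty+H^{1/2}(\R;\R^3)$. For $|v|<1$, let $\mathcal S_v$ be the set of $\qv\in\mathcal E$ such that $\Phi_t(\qv)=\qv(\cdot-vt)$ for all $t$. It contains the constant $\uu_\infty$. A \emph{soliton train} is a family $(\qv_v)_{|v|<1}$ with
\[
\qv_v\in\mathcal S_v,\qquad \sum_v\|\qv_v-\uu_\infty\|_{H^{1/2}}^2<\infty .
\]

\begin{theorem}[\textbf{Global linearization on the line}]\label{thm line}
There is a bijection $\mathcal F:\uu\mapsto(\qv_v)$ from $\mathcal E$ onto the set of all soliton trains, with the following properties.
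\begin{itemize}
\item[(i)] $E(\qv_v)=\pi(1-v^2)\dim\ker(T_\Ub-v)$, and
\[
E(\uu)=\sum_vE(\qv_v),\qquad \|\uu-\uu_\infty\|_{L^2}^2=\sum_v\|\qv_v-\uu_\infty\|_{L^2}^2 .
\]
\item[(ii)] $\mathcal F(\Phi_t\uu)=(\qv_v(\cdot-vt))_v$ for all $t\in\R$.
\item[(iii)] Finite trains correspond to rational maps. The maps of the finite truncations of $\mathcal F(\uu)$ converge to $\uu$ in $H^{1/2}$.
\item[(iv)] If $T_\Ub$ has simple discrete spectrum, then $\uu_j\to\uu$ in $H^{1/2}$ if and only if the soliton parameters converge in the sense of Definition \ref{def conv}.
\end{itemize}
\end{theorem}

\begin{remark}
The inverse of $\mathcal F$ is given by formula \eqref{inverse}. Ground states with distinct speeds $v_n$ and widths $\delta_n$ form a train exactly when
\[
\sum_n(1-v_n^2)(1+\delta_n)<\infty .
\]
There is no condition on the centers, the phases, or the gaps between the speeds.
\end{remark}

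\begin{theorem}[\textbf{Existence and bijectivity of the wave operators}]\label{thm wave}
Let $(\qv_v)$ be a soliton train, and let $v_1,v_2,\dots$ be the speeds of its nonconstant members. There is exactly one $\uu_0\in\mathcal E$ such that
\begin{align}\label{asymptotic}
\lim_{m\to\infty}\limsup_{t\to+\infty}\Big\|\Phi_t(\uu_0)-\uu_\infty-\sum_{n\leq m}\big(\qv_{v_n}(\cdot-v_nt)-\uu_\infty\big)\Big\|_{H^{1/2}}=0,
\end{align}
namely $\uu_0=\mathcal F^{-1}((\qv_v))$. The same statement holds, with the same $\uu_0$, as $t\to-\infty$.
\end{theorem}

\begin{remark}
The proof shows that two solutions coincide as soon as they have the same weak limit along every ray $x=vt$, $|v|<1$. Theorems \ref{thm line} and \ref{thm wave} are proved below for targets in any complex Grassmannian.
\end{remark}

We turn to the circle. Let $A\subset(-1,1)$ be a union of open intervals with disjoint closures. Write $\partial A$ for the set of their endpoints in $(-1,1)$, and assume that it has no accumulation point in $(-1,1)$. Let $\mathcal A$ be the set of all pairs $(A,(B_s)_{s\in\partial A})$ such that each $B_s$ is a finite Blaschke product (possibly a unimodular constant), $B_s(0)=0$ when $s$ is a right endpoint, and
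\[
\sum_{s\in\partial A}(1-s^2)\deg B_s<\infty .
\]

\begin{theorem}[\textbf{Nonlinear Fourier transform on the circle}]\label{thm circle}
There is a bijection $\uu\mapsto(A,(B_s))$ from $H^{1/2}(\T;\Ss^2)$ onto $\mathcal A$ with the following properties. The discrete eigenvalues of $T_\Ub$ are the points $s\in\partial A$ with $\deg B_s\geq1$, with multiplicity $\deg B_s$, and
\[
E(\uu)=\pi\sum_{s\in\partial A}(1-s^2)\deg B_s .
\]
Under the flow of \eqref{HWM}, the set $A$ is constant and $B_s(\eu^{\ii x})$ becomes $B_s(\eu^{\ii(x-st)})$.
\end{theorem}

Now fix a number $N$ of endpoints $s_1<\dots<s_N$, and fix whether $s_1$ is a left or a right endpoint. Take $B_s(\zeta)=\eu^{\ii\psi_s}\zeta$ at right endpoints and $B_s=\eu^{\ii\psi_s}$ at left endpoints. Let $\Psi(s,\psi)$ be the corresponding map. The symplectic form of \eqref{HWM} is $\omega_\uu(a,b)=\int_\T\uu\cdot(a\times b)\,dx$.

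\begin{theorem}[\textbf{Action--angle variables}]\label{thm aa}
The map $\Psi$ is smooth from $\{-1<s_1<\dots<s_N<1\}\times\T^N$ into $H^1(\T;\Ss^2)$, and
\[
\Psi^*\omega=2\pi\sum_{r=1}^Nds_r\wedge d\psi_{s_r}.
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm circle} covers every map of finite energy. The symplectic statement is proved only on these finite-dimensional strata.
\end{remark}

Rational solutions on the line with simple discrete spectrum are bounded in every Sobolev norm \cite{GL25}. The inverse transform shows that this is exceptional among smooth data.

\begin{theorem}[\textbf{Generic growth of Sobolev norms on the line}]\label{thm growth}
There is a dense $G_\delta$ subset of $\mathcal E\cap(\uu_\infty+H^\infty)$, for the $H^\infty$ topology, on which
\[
\lim_{t\to\pm\infty}\|\Phi_t(\uu_0)\|_{\dot H^s}=\infty\qquad\text{for every }s>1/2 .
\]
Here the norm of a map outside $\dot H^s$ is taken to be $+\infty$.
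\end{theorem}

The paper is organized as follows. Section \ref{sec prelim} collects the known results that we use. Section \ref{sec direct} defines the spectral data on the line, and Section \ref{sec vanishing} shows that they determine the map. Sections \ref{sec line}--\ref{sec growth} prove the five theorems in the order stated.

\section{Preliminaries}\label{sec prelim}

Let $\Gr_p(\C^d)$ be the set of Hermitian $d\times d$ matrices with $U^2=1$ and $\Tr U=d-2p$. The generalized equation is
\[
\partial_t\Ub=-\tfrac\ii2[\Ub,|D|\Ub],\qquad \Ub(t,x)\in\Gr_p(\C^d).
\]
For $d=2$, $p=1$ it is \eqref{HWM}, and $\|\Ub\|=\sqrt2\|\uu\|$ in every Sobolev norm.

In Sections \ref{sec direct}--\ref{sec wave} we fix a background $J\in\Gr_p(\C^d)$. We let $\mathcal E$ denote the set of $\Gr_p(\C^d)$-valued maps $\Ub=J+\Vb$ with $\Vb\in H^{1/2}(\R)$, and we define $\mathcal S_v$ and trains accordingly. On $L^2_+(\R;\C^d)$ put $T=T_\Ub$ and $Hf=(1-\Pi_+)(\Ub f)$. By \cite{GL25}, the operator $K=1-T^2=H^*H$ is of trace class,
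\begin{align}\label{trace}
\|\Vb\|_{\dot H^{1/2}}^2=4\pi\Tr K,
\end{align}
and $K$ has finite rank if and only if $\Ub$ is rational. Thus $(\ker K)^\perp$ is the orthogonal sum of the finite-dimensional spaces $\ker(T-v)$, $|v|<1$.

Let $Z=X^*$ be the closed operator with domain $\{f\in L^2_+:\widehat f\in H^1(\R_+)\}$ defined by $\widehat{Zf}=\ii\partial_\xi\widehat f$ on $\R_+$. Set
\[
hf=\frac{\widehat f(0^+)}{\sqrt{2\pi}}\quad(f\in\dom Z),\qquad kf=\frac1{\sqrt{2\pi}}\int_\R\Vb f\,dx\quad(f\in L^2_+).
\]
Then $k^*c=(2\pi)^{-1/2}\Pi_+\Vb c$, and integration by parts gives
\begin{align}\label{dissipative}
\langle Zf,g\rangle-\langle f,Zg\rangle=-\ii\langle hf,hg\rangle,\qquad f,g\in\dom Z .
\end{align}
If $L$ is bounded and self-adjoint and $\im z>0$, then $Z+L-z$ is invertible \cite[Lemma 3.2]{TT}. By \eqref{dissipative},
\begin{align}\label{hbound}
|h(Z+L-z)^{-1}f|^2\leq\frac{\|f\|^2}{2\im z}.
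\end{align}

\begin{proposition}[Tang and Tian {\cite[Lemma 3.1, Proposition 3.4]{TT}}]\label{flow line}
The flow of rational solutions extends to a continuous flow $\Phi_t$ on $\mathcal E$ which preserves $\|\Vb\|_{H^{1/2}}$. If $\Phi_t(\Ub)=J+\Vb(t)$, then
\begin{align}\label{explicit}
\Pi_+\Vb(t,z)=-\ii\,h(Z+tT-z)^{-1}k^*,\qquad t\in\R,\ \im z>0 .
\end{align}
For each $s\geq1/2$, rational maps are dense in $\mathcal E\cap(J+H^s)$.
\end{proposition}

On the circle, $1-T_\Ub^2$ is again of trace class, and $E(\uu)=\pi\Tr(1-T_\Ub^2)$. Let $S$ be multiplication by $\zeta=\eu^{\ii x}$ on $L^2_+(\T;\C^2)$, and let $\iota:\C^2\to L^2_+$ be the inclusion of the constants.

\begin{proposition}[G\'erard and Lenzmann \cite{GL26}]\label{flow circle}
The flow of rational solutions extends to a continuous flow on $H^{1/2}(\T;\Ss^2)$. Its Fourier coefficients are
\[
\widehat\Ub(t,n)=\iota^*(\eu^{-\ii tT_{\Ub_0}}S^*)^nT_{\Ub_0}\iota,\qquad n\geq0 .
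\]
\end{proposition}

\section{Eigenspaces of the Toeplitz operator}\label{sec direct}

The second assertion of the next lemma was proved in \cite{TT} for $\Vb\in C_0$. We remove this restriction by analytic continuation.

\begin{lemma}\label{domain}
Let $\Ub\in\mathcal E$. Then $T$ preserves $\dom Z$, and on this domain
\begin{align}\label{commutator}
ZT-TZ=\ii k^*h,\qquad hT=Jh+k .
\end{align}
Moreover, $\ker(T-v)\subset\dom Z$ for $|v|<1$, and $k=0$ on $\ker K$.
\end{lemma}

\begin{proof}
For $\xi>0$ we have $\widehat{Tf}=J\widehat f+\widehat{\Vb f}$, and $\widehat{\Vb f}=\frac1{2\pi}\widehat\Vb*\widehat f$ is continuous on $\R$. If $f\in\dom Z$, the derivative of $\widehat f$ on $\R$ is $-\ii\widehat{Zf}+\widehat f(0^+)\delta_0$. This gives \eqref{commutator}. If $Kf=0$, then $Hf=0$, so $\widehat{\Vb f}$ vanishes on $\R_-$. By continuity it vanishes at $0$, that is, $kf=0$.

By \eqref{commutator}, $T$ is bounded for the graph norm of $Z$. So $R_\lambda=(\lambda-T)^{-1}$ preserves $\dom Z$ for large $|\lambda|$. Applying \eqref{commutator} to $R_\lambda f$, with $f\in\dom Z$, we obtain
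\begin{align}\label{ZR}
ZR_\lambda f=R_\lambda Zf+\ii R_\lambda k^*(\lambda-J)^{-1}(hf+kR_\lambda f).
\end{align}
Both $R_\lambda f$ and the right side are holomorphic on the connected set $\C\setminus(\sigma(T)\cup\{\pm1\})$. Since the graph of $Z$ is closed, $R_\lambda f\in\dom Z$ and \eqref{ZR} hold on this whole set. Integrating around $v$ shows that the spectral projection $P_v$ preserves $\dom Z$. The space $P_v\dom Z$ is dense in the finite-dimensional space $\ker(T-v)$, so the two are equal.
\end{proof}

\begin{definition}
A \emph{block of speed} $v\in(-1,1)$ consists of a finite-dimensional Hilbert space $E_v$ and linear maps $Z_v:E_v\to E_v$ and $h_v:E_v\to\C^d$ such that $Z_v$ has no real eigenvalue and
\begin{align}\label{block}
Z_v-Z_v^*=-\ii h_v^*h_v,\qquad h_v^*(v-J)h_v=0 .
\end{align}
We allow $E_v=0$, identify unitarily equivalent blocks, and put $k_v=(v-J)h_v$. A family $\bb$ with one block for each speed is \emph{admissible} if
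\[
\|\bb\|^2:=4\pi\sum_v\Big((1-v^2)\dim E_v+\|k_v\|_{\mathfrak S_2}^2\Big)<\infty .
\]
\end{definition}

The spectrum of $Z_v$ lies in the open lower half-plane. Let $p_\pm=(1\pm J)/2$. The second relation in \eqref{block} says that $|p_\pm h_vf|^2=\frac{1\pm v}2|h_vf|^2$. Hence
\begin{align}\label{isotropy}
|k_vf|^2=(1-v^2)|h_vf|^2,\qquad |p_\pm k_vf|^2=\frac{1\mp v}2|k_vf|^2 .
\end{align}

Let $\bb$ be admissible. The set $\Lambda=\{v:E_v\neq0\}$ has no accumulation point in $(-1,1)$. Let $\Hfr=\bigoplus E_v$ be the Hilbert sum and $\Dfr\subset\Hfr$ the algebraic sum. For $f\in E_v$ define
\begin{align}\label{model}
\sT f=vf,\qquad \sh f=h_vf,\qquad \sk f=k_vf,\qquad \sZ f=Z_vf+\ii\sum_{w\neq v}\frac{k_w^*h_vf}{v-w}.
\end{align}
The series converges in $\Hfr$, because $v$ is isolated and $\sum\|k_w\|^2<\infty$. The operators $\sT$, $\sK=1-\sT^2$ and $\sk$ are bounded on $\Hfr$. The operators $\sZ$ and $\sh$ are defined on $\Dfr$ and are unbounded in general. Since $k_w^*h_v-h_w^*k_v=(w-v)h_w^*h_v$, the relations \eqref{dissipative} and \eqref{commutator} hold on $\Dfr$ for $\sZ,\sT,\sh,\sk$.

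\begin{proposition}[Spectral data]\label{direct}
Let $\Ub\in\mathcal E$. Put $E_v=\ker(T-v)$, $Z_v=P_vZ|_{E_v}$ and $h_v=h|_{E_v}$. These form an admissible family $\bb(\Ub)$, and the operators \eqref{model} are the restrictions of $T,h,k,Z$. Furthermore,
\begin{align}\label{Plancherel}
\|\Vb\|_{\dot H^{1/2}}^2=4\pi\sum_v(1-v^2)\dim E_v,\qquad \|\Vb\|_{L^2}^2=4\pi\sum_v\|k_v\|_{\mathfrak S_2}^2 .
\end{align}
\end{proposition}

\begin{proof}
For $f\in E_v$, the relations \eqref{commutator} give $kf=(v-J)hf$ and
\begin{align}\label{eigen}
(v-T)Zf=\ii k^*hf .
\end{align}
Projecting \eqref{eigen} onto $E_v$ gives the second relation in \eqref{block}; the first is \eqref{dissipative}. Projecting onto $\ker K$ shows that $Zf\in\Hfr$. Projecting onto $E_w$ then gives $Zf=\sZ f$.

Suppose that $Z_vf=yf$ with $y\in\R$. Then $hf=0$ by \eqref{block}, so $Zf\in E_v$ by \eqref{eigen}. Thus $Zf=yf$ and $\widehat f=c\,\eu^{-\ii y\xi}$, which forces $f=0$. Finally, \eqref{Plancherel} follows from \eqref{trace} and from $\|k\|_{\mathfrak S_2}^2=\frac1{2\pi}\|\Pi_+\Vb\|_{L^2}^2=\frac1{4\pi}\|\Vb\|_{L^2}^2$.
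\end{proof}

\section{A vanishing lemma}\label{sec vanishing}

\begin{lemma}\label{vanishing}
For every admissible family and every $z$ with $\im z>0$, the space $(\sZ-z)\Dfr$ is dense in $\Hfr$.
\end{lemma}

\begin{proof}
Let $f=(f_v)\in\Hfr$ and $a_v=k_vf_v$. By the Cauchy--Schwarz inequality, $\sum|a_v|<\infty$. Let $\chi\in C^1_c((-1,1))$ be real, so that $\chi(\sT)f\in\Dfr$. Put
\[
F(v)=\chi(v)(v-J)^{-1},\qquad F[v,w]=\frac{F(v)-F(w)}{v-w},\qquad F[v,v]=F'(v).
\]
We claim that
\begin{align}\label{Loewner}
2\im\langle\sZ\chi(\sT)f,f\rangle=\sum_{v,w}\langle F[v,w]a_v,a_w\rangle .
\end{align}
Since $h_vf_v=(v-J)^{-1}a_v$, the off-diagonal part of $\langle\sZ\chi(\sT)f,f\rangle$ is the absolutely convergent sum
\[
\sum_{v\neq w}\frac{\ii}{v-w}\langle F(v)a_v,a_w\rangle .
\]
Subtracting its conjugate, with $v$ and $w$ exchanged, gives the terms $v\neq w$ of \eqref{Loewner}. On the diagonal, \eqref{block} gives
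\[
\langle F'(v)a_v,a_v\rangle=-\chi(v)|h_vf_v|^2=2\chi(v)\im\langle Z_vf_v,f_v\rangle .
\]
This proves \eqref{Loewner}.

Let $\vartheta$ be smooth, with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Take $\chi_\varepsilon(v)=(1-v^2)\vartheta((1-v^2)/\varepsilon)$. Then
\[
F_\varepsilon(v)=-(v+J)\,\vartheta\big((1-v^2)/\varepsilon\big).
\]
On the range of $p_\pm$ this is a scalar function $F^\pm_\varepsilon$, and $|(F_\varepsilon^\pm)'(v)|\leq C/(1\mp v)$ with $C$ independent of $\varepsilon$. The logarithmic mean of two positive numbers is at least their geometric mean, so
\[
|F^\pm_\varepsilon[v,w]|\leq C\,(1\mp v)^{-1/2}(1\mp w)^{-1/2}.
\]
By \eqref{isotropy}, these singular factors are cancelled by the size of $p_\pm a_v$ and $p_\pm a_w$. Hence
\[
|\langle F_\varepsilon[v,w]a_v,a_w\rangle|\leq C|a_v||a_w| .
\]
For fixed $v$ and $w$ we have $F_\varepsilon[v,w]=-1$ when $\varepsilon$ is small. Dominated convergence gives
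\begin{align}\label{Lyapunov}
\lim_{\varepsilon\to0}2\im\langle\sZ\chi_\varepsilon(\sT)f,f\rangle=-\Big|\sum_va_v\Big|^2=-|\sk f|^2 .
\end{align}

Now let $f$ be orthogonal to $(\sZ-z)\Dfr$. Then $\langle\sZ\chi_\varepsilon(\sT)f,f\rangle=z\langle\chi_\varepsilon(\sT)f,f\rangle$, and \eqref{Lyapunov} becomes
\[
2\im z\,\langle\sK f,f\rangle+|\sk f|^2=0 .
\]
Since $\sK$ is nonnegative and injective on $\Hfr$, we get $f=0$.
\end{proof}

\begin{proposition}[Uniqueness]\label{unique}
A map $\Ub\in\mathcal E$ is determined by $\bb(\Ub)$. More precisely, for $\im z>0$ there is a unique bounded operator $G(z):\Hfr\to\C^d$ with $G(z)(\sZ-z)=\sh$ on $\Dfr$, and
\begin{align}\label{inverse}
\Pi_+\Vb(z)=-\ii\,G(z)\sk^* .
\end{align}
\end{proposition}

\begin{proof}
By \eqref{hbound} and Proposition \ref{direct}, the restriction of $h(Z-z)^{-1}$ to $\Hfr$ has the required property. It is the only such operator by Lemma \ref{vanishing}. The range of $k^*$ lies in $\Hfr$, so \eqref{inverse} is \eqref{explicit} at $t=0$. Finally, $\Vb=\Pi_+\Vb+(\Pi_+\Vb)^*$.
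\end{proof}

\section{Proof of Theorem \ref{thm line}: Global linearization on the line}\label{sec line}

We first realize finite families.

\begin{lemma}\label{finite}
Let $\bb$ be a family with $\Lambda$ finite. Then $\sZ$ has no real eigenvalue. With $R=(\sZ-x)^{-1}$, the rational map
\begin{align}\label{rational}
\Ub(x)=J-\ii\,\sh R\sk^*+\ii\,\sk R^*\sh^*,\qquad x\in\R,
\end{align}
belongs to $\mathcal E$, and $\bb(\Ub)=\bb$.
\end{lemma}

\begin{proof}
By \eqref{model} and \eqref{Lyapunov},
\begin{gather*}
\sZ-\sZ^*=-\ii\sh^*\sh,\qquad \sZ\sT-\sT\sZ=\ii\sk^*\sh,\qquad \sZ\sK-\sK\sZ^*=-\ii\sk^*\sk,\\
\sh\sT=J\sh+\sk,\qquad J\sk+\sk\sT+\sh\sK=0 .
\end{gather*}
For real $y$, the operator $\sh$ vanishes on $\ker(\sZ-y)$, so this kernel is $\sT$-invariant. If it were nonzero, it would contain a nonzero vector of some $E_v$, and $y$ would be an eigenvalue of $Z_v$. Hence the spectrum of $\sZ$ lies in the open lower half-plane.

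The first three relations give
\[
\ii R^*\sh^*\sh R=R-R^*,\qquad \ii R\sk^*\sh R=\sT R-R\sT,\qquad \ii R\sk^*\sk R^*=R\sK-\sK R^* .
\]
Using these, the adjoint of the middle one, and the last two relations, we find
\begin{align}\label{two}
\Ub\,\sh R=\sh R\sT-\sk R^*,\qquad \Ub\,\sk R^*=-\sk R^*\sT-\sh R\sK .
\end{align}
So $\Ub(x)$ preserves $\ran\sh+\ran\sk$, and applying \eqref{two} twice shows that $\Ub(x)^2=1$ there. The orthogonal complement is also invariant, and on it $\Ub(x)=J$. Thus $\Ub^2=1$. By continuity $\Tr\Ub=\Tr J$, so $\Ub\in\mathcal E$.

Define $\cO f=-\ii(2\pi)^{-1/2}\sh Rf\in L^2_+$. For $\xi>0$,
\begin{align}\label{Fourier}
\widehat{\cO f}(\xi)=\sqrt{2\pi}\,\sh\eu^{-\ii\xi\sZ}f,\qquad \widehat\Vb(\xi)=2\pi\,\sh\eu^{-\ii\xi\sZ}\sk^* .
\end{align}
Since $\partial_\xi\|\eu^{-\ii\xi\sZ}f\|^2=-|\sh\eu^{-\ii\xi\sZ}f|^2$, the map $\cO$ is an isometry. Also $Z\cO=\cO\sZ$ and $h\cO=\sh$. The function $\sk R^*f$ is orthogonal to $L^2_+$, so \eqref{two} gives $T\cO=\cO\sT$. For $g\perp L^2_+$ and $\xi>0$,
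\[
\widehat{H^*g}(\xi)=\sh\eu^{-\ii\xi\sZ}\int_{-\infty}^0\eu^{\ii\eta\sZ}\sk^*\widehat g(\eta)\,d\eta .
\]
Hence $\ran\cO$ contains $\overline{\ran H^*}=(\ker K)^\perp$. So $\cO$ maps each $E_v$ onto $\ker(T-v)$ and identifies the blocks.
\end{proof}

\begin{definition}\label{def conv}
Admissible families $\bb^j$ \emph{converge} to an admissible family $\bb$ if $\|\bb^j\|\to\|\bb\|$ and the following holds for each $v\in\Lambda$. For large $j$, the family $\bb^j$ has a block of some speed $v^j$ which can be written as $(E_v,Z_v^j,h_v^j)$, with $(v^j,Z_v^j,h_v^j)\to(v,Z_v,h_v)$.
\end{definition}

\begin{lemma}\label{limit}
Let $\Ub_j\in\mathcal E$ and suppose that $\bb(\Ub_j)$ converges to $\bb$. Then $\Ub_j$ converges in $H^{1/2}$ to a map $\Ub\in\mathcal E$ with $\bb(\Ub)=\bb$.
\end{lemma}

\begin{proof}
By Proposition \ref{unique}, it suffices to prove this along a subsequence. By \eqref{Plancherel}, $\|\Vb_j\|_{H^{1/2}}\to\|\bb\|$. We may therefore assume that $\Vb_j\to\Vb$ weakly in $H^{1/2}$ and almost everywhere. Then $\Ub\in\mathcal E$, $\|\Vb\|_{H^{1/2}}\leq\|\bb\|$, and $T_{\Ub_j}\to T=T_\Ub$ strongly.

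Let $\cO_j:E_v\to\ker(T_{\Ub_j}-v^j)$ be the unitary maps of Definition \ref{def conv}. By a diagonal extraction, $\cO_jf\rightharpoonup\cO f$ for all $f\in\Dfr$. The operator $\cO$ extends to a contraction on $\Hfr$, and $T\cO=\cO\sT$.

Fix $v\in\Lambda$ and $f\in E_v$. For a finite set $\Lambda'\subset\Lambda$ containing $v$, let $\tau$ be the contribution of $\Lambda\setminus\Lambda'$ to $\|\bb\|^2$. The blocks of $\Ub_j$ which are not matched with $\Lambda'$ contribute $\tau+o(1)$ to $\|\bb(\Ub_j)\|^2$. Their speeds $w$ thus satisfy $4\pi(1-w^2)\leq\tau+o(1)$, and so stay away from $v$ when $\tau$ is small. By \eqref{model}, the components of $Z\cO_jf$ in these blocks have total norm at most $C_v(\tau+o(1))^{1/2}\|f\|$. The finitely many other components converge weakly. Letting $\tau\to0$, we get $Z\cO_jf\rightharpoonup\cO\sZ f$. The graph of $Z$ is weakly closed and $h$ is continuous on it. Therefore
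\[
\cO f\in\dom Z,\qquad Z\cO f=\cO\sZ f,\qquad h\cO f=h_vf .
\]

The operator $\cO^*\cO$ commutes with $\sT$; let $M_v$ be its restriction to $E_v$. Applying \eqref{dissipative} to $\cO f$ and $\cO g$, with $f,g\in E_v$, gives
\[
M_vZ_v-Z_v^*M_v=-\ii h_v^*h_v=Z_v-Z_v^* .
\]
Thus $(1-M_v)Z_v=Z_v^*(1-M_v)$. The spectra of $Z_v$ and $Z_v^*$ are disjoint, so $M_v=1$. Hence $\cO$ is an isometry.

Since $k\cO=k_v$ on $E_v$, formula \eqref{Plancherel} now gives $\|\Vb\|_{H^{1/2}}\geq\|\bb\|$, with strict inequality unless $\cO E_v=\ker(T-v)$ for every $v\in(-1,1)$. We already know the reverse inequality. So $\bb(\Ub)=\bb$, and the convergence of the norms shows that $\Vb_j\to\Vb$ strongly.
\end{proof}

\begin{lemma}\label{continuity}
Let $\Ub_j\to\Ub$ in $\mathcal E$, and let $v\in(-1,1)$ be a simple eigenvalue of $T_\Ub$. For large $j$, the operator $T_{\Ub_j}$ has a simple eigenvalue $v^j\to v$ whose block converges to the block of $v$.
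\end{lemma}

\begin{proof}
We have $T_{\Ub_j}\to T_\Ub$ strongly, while the corresponding operators $k$ and $K$ converge in norm. Write a function $\phi\in C_c((-1,1))$ as $\phi(w)=\phi_1(w)(1-w^2)$. As $K$ is compact, it follows that $\phi(T_{\Ub_j})\to\phi(T_\Ub)$ in norm. Hence, for large $j$, a fixed small neighborhood of $v$ contains exactly one eigenvalue $v^j$ of $T_{\Ub_j}$. It is simple and tends to $v$. On a small circle around $v$, the resolvents are uniformly bounded and converge strongly. Let $\varphi$ be a unit eigenvector for $v$. Integrating \eqref{ZR} for $\Ub_j$, with $f=\varphi$, shows that $P_{v^j}\varphi\to\varphi$ in the graph norm of $Z$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm line}]
The finite truncations of an admissible family converge to it. By Lemmas \ref{finite} and \ref{limit}, every admissible family is therefore $\bb(\Ub)$ for some $\Ub\in\mathcal E$. By Proposition \ref{unique}, $\Ub\mapsto\bb(\Ub)$ is a bijection.

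Fix $\Ub$ and $t$, and let $\Ub'$ be the map with the blocks $(E_v,Z_v+tv,h_v)$. For this family, $\sZ$ is replaced by $\sZ+t\sT$, while $\sh$ and $\sk$ are unchanged. Its operator $G(z)$ is therefore the restriction of $h(Z+tT-z)^{-1}$ to $\Hfr$. Comparing \eqref{inverse} with \eqref{explicit} gives $\Ub'=\Phi_t(\Ub)$. So the flow acts on the blocks by $Z_v\mapsto Z_v+tv$.

The translation $\Ub\mapsto\Ub(\cdot-a)$ acts by $Z_w\mapsto Z_w+a$ on all blocks. Comparing the traces of $Z_w+tw$ and $Z_w+tv$, we see that $\Ub\in\mathcal S_v$ if and only if all its blocks of speed $w\neq v$ are zero. Thus $\mathcal S_v$ is in bijection with the blocks of speed $v$, through
\begin{align}\label{soliton}
\Pi_+(\Qv_v-J)(x)=-\ii\,h_v(Z_v-x)^{-1}k_v^* .
\end{align}
Define $\mathcal F(\Ub)=(\Qv_v)$, where $\Qv_v$ corresponds to the block of speed $v$ in $\bb(\Ub)$. By \eqref{Plancherel}, a family of blocks is admissible exactly when $(\Qv_v)$ is a train. Hence $\mathcal F$ is bijective, and (i) and (ii) hold. Statements (iii) and (iv) follow from Lemmas \ref{finite}--\ref{continuity} and \eqref{Plancherel}.
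\end{proof}

\section{Proof of Theorem \ref{thm wave}: Existence and bijectivity of the wave operators}\label{sec wave}

The next lemma adapts the resolvent argument of \cite[Section 6]{TT}, which goes back to \cite{GGM,GaG}, to blocks of any dimension.

\begin{lemma}\label{rays}
Let $\mathcal F(\Ub)=(\Qv_v)$ and $\Phi_t(\Ub)=J+\Vb(t)$. For every $v\in(-1,1)$,
\[
\Vb(t,\cdot+vt)\rightharpoonup\Qv_v-J\quad\text{in }H^{1/2}\text{ as }t\to\pm\infty .
\]
\end{lemma}

\begin{proof}
Fix $z$ with $\im z>0$, and put $G_t=h(Z+t(T-v)-z)^{-1}$. These operators are uniformly bounded by \eqref{hbound}. For $f\in E_w$,
\[
hf=G_t(Z-z)f+t(w-v)G_tf .
\]
Taking $w\neq v$ shows that $G_t\to0$ on $E_w$, and hence on $\Hfr\ominus E_v$. Taking $w=v$ then gives $G_t(Z_v-z)f\to h_vf$. So $G_tk^*\to h_v(Z_v-z)^{-1}k_v^*$. By \eqref{explicit} and \eqref{soliton}, $\Pi_+\Vb(t,z+vt)\to\Pi_+(\Qv_v-J)(z)$. Since $\Vb(t)$ is bounded in $H^{1/2}$, the weak convergence follows.
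\end{proof}

\begin{proof}[Proof of Theorem \ref{thm wave}]
Let $\Ub_0=\mathcal F^{-1}((\Qv_v))$. Translates with different speeds become orthogonal as $|t|\to\infty$. Expanding the square, and using Lemma \ref{rays} and \eqref{Plancherel}, we obtain
\[
\lim_{t\to\pm\infty}\Big\|\Vb(t)-\sum_{n\leq m}(\Qv_{v_n}-J)(\cdot-v_nt)\Big\|_{H^{1/2}}^2=\sum_{n>m}\|\Qv_{v_n}-J\|_{H^{1/2}}^2 .
\]
This proves \eqref{asymptotic} in both time directions. Conversely, suppose that some $\Ub_0'\in\mathcal E$ satisfies \eqref{asymptotic} in one time direction. Then the weak limit of its solution along each ray $x=vt$ is $\Qv_v$. Lemma \ref{rays} gives $\mathcal F(\Ub_0')=(\Qv_v)$, and so $\Ub_0'=\Ub_0$.
\end{proof}

\section{Proof of Theorem \ref{thm circle}: Nonlinear Fourier transform on the circle}\label{sec circle}

In this section $j\in\{0,1\}$ and $j'=1-j$.

\begin{definition}
A \emph{chain} consists of Hilbert spaces $\cH_j$, self-adjoint contractions $T_j$ on $\cH_j$ with $1-T_j^2$ of trace class, unit vectors $e_j\in\cH_j$, and isometries $W_j:\cH_{j'}\to\cH_j$ with range $e_j^\perp$. We require that
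\begin{align}\label{chain}
W_j^*T_jW_j=T_{j'},\qquad (\lambda^2-1)\,m_0(\lambda)m_1(\lambda)=1,
\end{align}
where $m_j(\lambda)=\langle(\lambda-T_j)^{-1}e_j,e_j\rangle=\int(\lambda-v)^{-1}d\nu_j(v)$.
\end{definition}

For a chain, put $S=W_0W_1$ and $\iota c=c_1e_0+c_2W_0e_1$ for $c\in\C^2$. Then $S$ is an isometry, $1-SS^*=\iota\iota^*$ and $S^*T_0S=T_0$. We call $\iota^*S^{*n}T_0\iota$, $n\geq0$, the \emph{coefficients} of the chain.

\begin{lemma}\label{concrete}
Let $\uu\in H^{1/2}(\T;\Ss^2)$. Take $\cH_j=L^2_+(\T;\C^2)$, $e_j=e:=(1,0)$, and $W_j=W$, where $W(f_1,f_2)=(\zeta f_2,f_1)$. With $T_0=T_\Ub$ and $T_1=W^*T_\Ub W$, this is a chain, and its coefficients are $\widehat\Ub(n)$.
\end{lemma}

\begin{proof}
We have $W^2=S$, and $T_1$ is the Toeplitz operator of another $\Gr_1(\C^2)$-valued map in $H^{1/2}$. Only the second identity in \eqref{chain} needs a proof. Let $\lambda>1$, and let $Y$ be the matrix function whose columns are $(\lambda-T_0)^{-1}e$ and $(\lambda-T_0)^{-1}We$. Then $(\lambda-\Ub)Y-1$ has only negative frequencies. Since $\det(\lambda-\Ub)=\lambda^2-1$, the same is true of the integrable function $(\lambda^2-1)\det Y-1$. But $\det Y$ has only nonnegative frequencies. Hence $\det Y(0)=(\lambda^2-1)^{-1}$, where $Y(0)=\iota^*(\lambda-T_0)^{-1}\iota$. The resolvent formula for the compression of $T_0$ to $e^\perp$ gives $m_1=Y_{22}(0)-Y_{21}(0)Y_{12}(0)/Y_{11}(0)$. So $m_0m_1=\det Y(0)$.
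\end{proof}

\subsection*{The data of a chain}
Put $w_{j'}=W_j^*T_je_j$ and $a_j=\langle T_je_j,e_j\rangle$. In the decomposition $\cH_j=\C e_j\oplus W_j\cH_{j'}$,
\begin{align}\label{arrow}
T_j=\begin{pmatrix}a_j&w_{j'}^*\\ w_{j'}&T_{j'}\end{pmatrix},\qquad
W_j^*(\lambda-T_j)^{-1}e_j=m_j(\lambda)(\lambda-T_{j'})^{-1}w_{j'} .
\end{align}
Hence $1/m_j=\lambda-a_j-\langle(\lambda-T_{j'})^{-1}w_{j'},w_{j'}\rangle$. On the other hand, \eqref{chain} gives
\begin{align}\label{reciprocal}
\frac1{m_j(\lambda)}=(\lambda^2-1)m_{j'}(\lambda)=\lambda+a_{j'}-\int\frac{(1-v^2)\,d\nu_{j'}(v)}{\lambda-v}.
\end{align}
So $a_0+a_1=0$, and the spectral measure of $w_j$ for $T_j$ is $(1-v^2)\nu_j$. Let $\mathcal C_j$ and $\mathcal D_j$ be the cyclic subspaces of $e_j$ and $w_j$ for $T_j$. By \eqref{arrow}, $\mathcal C_j=\C e_j\oplus W_j\mathcal D_{j'}$. Moreover,
\begin{align}\label{complement}
W_j^*:\mathcal C_j^\perp\to\mathcal D_{j'}^\perp\quad\text{is unitary and intertwines $T_j$ with $T_{j'}$.}
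\end{align}

The function $m_0$ is meromorphic off $\pm1$ and strictly decreasing between its poles. Put $A=\{v\in(-1,1):m_0(v)<0\}$. The right endpoints of $A$ are the poles of $m_0$ in $(-1,1)$; we say that they have type $0$. The left endpoints are the zeros of $m_0$, that is, the poles of $m_1$; they have type $1$. The exponential representation of Herglotz functions \cite{AD} gives
\begin{align}\label{exponential}
m_0(\lambda)=\frac1{\lambda+1}\exp\int_A\frac{dv}{\lambda-v},\qquad
m_1(\lambda)=\frac1{\lambda+1}\exp\int_{(-1,1)\setminus A}\frac{dv}{\lambda-v}.
\end{align}
Conversely, for every set $A$ as in the definition of $\mathcal A$, these formulas define functions with $(\lambda^2-1)m_0m_1=1$. They are the Cauchy transforms of probability measures $\nu_j$, and $\nu_j$ is carried by $\{\pm1\}$ and the endpoints of type $j$.

Write $\cH_j(s)=\ker(T_j-s)$, and let $s\in\partial A$ have type $j$. Let $\epsilon_s$ and $\epsilon'_s$ be the normalized projections of $e_j$ and $w_j$ onto $\cH_j(s)$. The vectors $e_{j'}$ and $w_{j'}$ are orthogonal to $\cH_{j'}(s)$. By \eqref{complement}, the maps
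\[
\cH_j(s)\ominus\epsilon_s\xrightarrow{\ W_j^*\ }\cH_{j'}(s)\xrightarrow{\ W_{j'}^*\ }\cH_j(s)\ominus\epsilon_s'
\]
are unitary. We extend their product to a unitary operator $\Gamma_s$ on $\cH_j(s)$ by setting $\Gamma_s\epsilon_s=\epsilon_s'$. If $s\in(-1,1)\setminus\partial A$, the same argument shows that $S^*$ is unitary on $\cH_0(s)$, and that $\dim\cH_1(s)=\dim\cH_0(s)$.

We call the chain \emph{reduced} if $\cH_0(s)=0$ for $s\in(-1,1)\setminus\partial A$ and each $\epsilon_s$ is cyclic for $\Gamma_s$. The chain of a map is reduced. Otherwise the backward shift would act unitarily on a nonzero subspace, whereas its powers tend to $0$.

For a reduced chain, let $Q_s$ be the orthogonal projection onto $\epsilon_s^\perp$, and put
\begin{align}\label{Schur}
b_s(\zeta)=\big\langle(1-\zeta\Gamma_sQ_s)^{-1}\Gamma_s\epsilon_s,\epsilon_s\big\rangle .
\end{align}
Equivalently, $\langle(1-\zeta\Gamma_s)^{-1}\epsilon_s,\epsilon_s\rangle=(1-\zeta b_s(\zeta))^{-1}$. This is the classical bijection between unitary operators on an $n$-dimensional space with a cyclic unit vector, up to equivalence, and Blaschke products of degree $n-1$; see \cite[Section 1.3]{Si}. Set $B_s(\zeta)=\zeta b_s(\zeta)$ for type $0$, and $B_s=b_s$ for type $1$. In both cases $\deg B_s=\dim\cH_0(s)$. Thus $(A,(B_s))\in\mathcal A$, and we call this pair the \emph{data} of the chain.

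\begin{lemma}\label{abstract}
Every element of $\mathcal A$ is the data of a reduced chain. The coefficients of a reduced chain depend only on its data.
\end{lemma}

\begin{proof}
Consider a reduced chain. For $s$ of type $j$, identify $\cH_{j'}(s)$ with $\cH_j(s)\ominus\epsilon_s$ by means of $W_j^*$. If $\nu_j(\{\pm1\})>0$, let $\epsilon_{\pm1}\in\cH_j$ be the normalized projection of $e_j$ onto $\cH_j(\pm1)$. Summing over the atoms of $\nu_j$, we have
\begin{align}\label{vectors}
e_j=\sum_s\sqrt{\nu_j(\{s\})}\,\epsilon_s,\qquad w_j=\sum_{|s|<1}\sqrt{(1-s^2)\nu_j(\{s\})}\,\Gamma_s\epsilon_s .
\end{align}
Let $\mathcal M_j$ be the closed span of $\mathcal C_j$ and the spaces $\cH_j(s)$, $|s|<1$. Then $W_j^*$ maps $\mathcal M_j$ into $\mathcal M_{j'}$ according to the following rules.
\begin{itemize}
\item[(a)] On $\mathcal C_j$ it is given by \eqref{arrow}.
\item[(b)] On $\cH_j(s)\ominus\epsilon_s$, for $s$ of type $j$, it is the identity.
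\item[(c)] On $\cH_j(s)$, for $s$ of type $j'$, it is $\Gamma_s$.
\end{itemize}
By \eqref{exponential} and \eqref{Schur}, all these objects are determined by the data, up to unitary equivalence. Each entry of a coefficient, or its conjugate, is obtained by applying $W_0^*$ and $W_1^*$ alternately to some $T_je_j$ and pairing with $e_0$ or $e_1$. This proves the second assertion.

Conversely, let data be given. They define $\nu_j$ and the pairs $(\Gamma_s,\epsilon_s)$. Let $\cH_j$ be the orthogonal sum of the eigenspaces $\cH_j(s)$ just described and of two separable infinite-dimensional eigenspaces $\cH_j(\pm1)$. Choose unit vectors $\epsilon_{\pm1}$ in the latter, and define $e_j$ and $w_j$ by \eqref{vectors}. By \eqref{reciprocal}, the matrix in \eqref{arrow}, acting on $\C\oplus\mathcal D_{j'}$, has the cyclic vector $1\oplus0$ with spectral measure $\nu_j$. It is therefore unitarily equivalent to $T_j$ on $\mathcal C_j$, with $1\oplus0$ sent to $e_j$. This defines $W_j$ on $\mathcal D_{j'}$. On $\mathcal D_{j'}^\perp$ we use (b) and (c) for $|s|<1$, and any unitary map from $\cH_{j'}(\pm1)$ onto $\cH_j(\pm1)\cap\mathcal C_j^\perp$. Then \eqref{chain} holds. The operator $1-T_0^2$ is of trace class by the definition of $\mathcal A$, and so is $1-T_1^2=W_0^*(1-T_0^2)W_0+w_1w_1^*$. This is a reduced chain with the given data.
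\end{proof}

\begin{lemma}\label{realization}
Every reduced chain has the same data as the chain of some $\uu\in H^{1/2}(\T;\Ss^2)$.
\end{lemma}

\begin{proof}
Write $T=T_0$, $K=1-T^2$ and $\beta=\iota^*TS$. From $S^*TS=T$ and $SS^*+\iota\iota^*=1$ we get
\[
TS=ST+\iota\beta,\qquad S^*KS=K-\beta^*\beta .
\]
Let $\mathcal N=\bigcap_nS^n\cH_0$ be the unitary part in the Wold decomposition of $S$. Sum the second identity over an orthonormal basis of $\mathcal N$. Since $S$ is unitary on $\mathcal N$ and $K$ is of trace class, we obtain $\beta=0$ on $\mathcal N$. Hence $TS^ng=S^nTg$ for $g\in\mathcal N$, and so $T\mathcal N\subset\mathcal N$. Thus $\mathcal N$ reduces both $S$ and $T$, they commute on it, and it is orthogonal to $e_0$ and $W_0e_1$.

Let $s\in\partial A$ and $\mathcal N_s=\mathcal N\cap\cH_0(s)$. If $s$ has type $0$, then $\mathcal N_s$ is orthogonal to $\epsilon_s$ and invariant under $\Gamma_s$. If $s$ has type $1$, the same is true of $W_0^*\mathcal N_s$. By cyclicity, $\mathcal N_s=0$. So $\mathcal N\subset\ker K$. Removing $\mathcal N$ from $\cH_0$ and $W_0^*\mathcal N$ from $\cH_1$ leaves a chain with the same data, and we may assume that $\mathcal N=0$.

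Now the vectors $S^ne_0$ and $S^nW_0e_1$, $n\geq0$, form an orthonormal basis of $\cH_0$. Together with the analogous basis of $\cH_1$, it identifies both spaces with $L^2_+(\T;\C^2)$ and both $W_j$ with $W$. Since $S^*TS=T$, the Brown--Halmos theorem gives $T=T_\Ub$ for a bounded Hermitian symbol $\Ub$. The operators $S^{*n}KS^n$ converge weakly to $T_{1-\Ub^2}$. They also converge to $0$, because $K$ is compact. Hence $\Ub^2=1$. Then $K=H^*H$, so the Hankel operator $H$ is Hilbert--Schmidt and $\Ub\in H^{1/2}$. The function $\Tr\Ub$ is integer-valued and lies in $H^{1/2}(\T)$, so it is constant \cite{BN}. Its mean is $a_0+a_1=0$. Therefore $\Ub=\uu\cdot\boldsymbol\sigma$ with $\uu\in H^{1/2}(\T;\Ss^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm circle}]
Assign to $\uu$ the data of its chain. This map is injective by Lemmas \ref{concrete} and \ref{abstract}. It is onto $\mathcal A$ by Lemmas \ref{abstract} and \ref{realization}. The statements on the spectrum and the energy follow from $\deg B_s=\dim\cH_0(s)$.

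In the chain of $\uu_0$, replace $W_1$ by $W_1\eu^{\ii tT_0}$. The result is a chain with the same $m_j$. By Proposition \ref{flow circle}, its coefficients are $\widehat\Ub(t,n)$. The vector $w_0$ becomes $\eu^{-\ii tT_0}w_0$, and $w_1$ is unchanged. So $\Gamma_sQ_s$ is multiplied by $\eu^{-\ii ts}$ for both types, while $\Gamma_s\epsilon_s$ is multiplied by $\eu^{-\ii ts}$ for type $0$ only. The new chain is reduced, since $\Gamma_s$ still has no eigenvector orthogonal to $\epsilon_s$. By \eqref{Schur}, its data are $A$ and the functions $B_s(\eu^{-\ii ts}\zeta)$. By Lemma \ref{abstract}, the map with these data has the Fourier coefficients $\widehat\Ub(t,n)$, so it is $\uu(t)$.
\end{proof}

\section{Proof of Theorem \ref{thm aa}: Action--angle variables}\label{sec aa}

As in \cite{GG12}, we compute the Hamiltonian flow of a generating function.

On the given stratum, the spaces $\mathcal M_j$ have finite dimension. By \eqref{arrow} and \eqref{vectors}, the matrices of $W_j^*$ in the bases $(\epsilon_s)$ depend smoothly on $(s,\psi)$, and they are real when $\psi=0$. The powers of $S^*$ on $\mathcal M_0$ tend to $0$, so its spectral radius is less than $1$. Hence the Fourier coefficients of $\Psi$, and their derivatives in $(s,\psi)$, decay exponentially, locally uniformly. This proves smoothness.

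The Hamiltonian vector field of a function $F$ is $X_F=\uu\times\nabla F$, and $\omega(X_F,\cdot)=-dF$. Take $F=m_0(\lambda)$ with $\lambda$ large and real. Write $T=T_\Ub$, $R_\mu=(\mu-T)^{-1}$, $\phi=R_\lambda e$ and $\tilde e=We$. Then $dF=\frac1{2\pi}\int\phi^*\,d\Ub\,\phi\,dx$, so the flow of $-2\pi X_F$ is
\begin{align}\label{generating}
\partial_\tau\Ub=\ii[\Ub,\phi\phi^*].
\end{align}
For large $\lambda$, the Neumann series for $\phi$ converges in $H^1$. Thus \eqref{generating} is a smooth differential equation in $H^1$ near the given map, and it preserves the target.

The function $\chi=(\lambda-\Ub)\phi$ has only nonpositive frequencies, and $[\Ub,\phi\phi^*]=\phi\chi^*-\chi\phi^*$. Let $T_\phi$ be multiplication by $\phi$ from the scalar Hardy space into $L^2_+(\T;\C^2)$, and put $L=T_\phi T_\phi^*$. Since $(\lambda-T)T_\phi=T_\chi$, we have
\[
[T,L]=T_\phi T_{\chi^*}-T_\chi T_{\phi^*}=T_{[\Ub,\phi\phi^*]} .
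\]
So $\partial_\tau T=\ii[T,L]$. We also have
\[
Le=F\phi,\qquad L\tilde e=\langle\tilde e,\phi\rangle\phi,\qquad [S^*,L]f=\langle f,\phi\rangle S^*\phi .
\]

We pass to the unitary frame generated by $-\ii L$, and denote derivatives in this frame by a dot. Then $\dot T=0$, $\dot e=\ii FR_\lambda e$ and $\dot{\tilde e}=\ii\langle\tilde e,\phi\rangle\phi$. In particular, $m_0$ and the multiplicities of the eigenvalues of $T$ are conserved. So the solution stays in the stratum, and only the angles move.

For $w_0=S^*T\tilde e$, the identity $T\phi=\lambda\phi-e$ gives
\[
\dot w_0=-\ii\langle T\tilde e,\phi\rangle S^*\phi+\ii\langle\tilde e,\phi\rangle S^*T\phi=0 .
\]
If $s$ has type $0$, then $\psi_s=\arg\langle P_sw_0,e\rangle$, where $P_s$ is the spectral projection of $T$. Hence $\dot\psi_s=-F/(\lambda-s)$.

If $s$ has type $1$, it is not an eigenvalue of $T$, and $m_0(s)=0$. By \eqref{arrow}, $\langle R_se,\tilde e\rangle$ is a negative multiple of $\eu^{\ii\psi_s}$. The resolvent identity gives
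\[
\frac{d}{d\tau}\langle R_se,\tilde e\rangle=\ii F\langle R_sR_\lambda e,\tilde e\rangle-\ii\langle\phi,\tilde e\rangle\langle R_sR_\lambda e,e\rangle=\frac{\ii F}{\lambda-s}\langle R_se,\tilde e\rangle .
\]
Hence $\dot\psi_s=F/(\lambda-s)$.

By \eqref{exponential}, in both cases $\dot\psi_s=-\partial F/\partial s$. Therefore
\[
X_F=\frac1{2\pi}\sum_s\frac{\partial F}{\partial s}\,\partial_{\psi_s}.
\]
The functions $\lambda\mapsto(\lambda-s)^{-1}$ are linearly independent, so $\Psi^*\omega(\partial_{\psi_s},\cdot)=-2\pi\,ds$ for every $s$. The closed form $\Psi^*\omega-2\pi\sum ds\wedge d\psi_s$ thus contains no $d\psi$, and so it does not depend on $\psi$.

At $\psi=0$, the Fourier coefficients of $\Ub$ are real. Then $u_1,u_3$ are even and $u_2$ is odd, and the same holds for their derivatives in $s$. The integrand of $\omega(\partial_{s_r}\uu,\partial_{s_{r'}}\uu)$ is odd, so the form vanishes. This proves Theorem \ref{thm aa}. \qed

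\section{Proof of Theorem \ref{thm growth}: Generic growth of Sobolev norms}\label{sec growth}

We use a Baire argument, as in \cite{Ha,GG17}. After a rotation, $J=\sigma_3$. A one-dimensional block has the form
\[
Z_v=y-\ii\delta,\qquad h_v=\sqrt{2\delta}\,a(v,\theta),\qquad a(v,\theta)=\Big(\sqrt{\tfrac{1+v}2},\ \sqrt{\tfrac{1-v}2}\,\eu^{\ii\theta}\Big)^{\!\top}.
\]
By \eqref{Fourier}, Lemma \ref{rays} and weak lower semicontinuity, a solution having this block satisfies
\begin{align}\label{lower}
\liminf_{t\to\pm\infty}\|\Vb(t)\|_{\dot H^s}^2\geq\|\Qv_v\|_{\dot H^s}^2=4\pi\,\Gamma(2s+1)(1-v^2)(2\delta)^{1-2s}.
\end{align}
Let $\mathcal G_n$ be the set of smooth data having a simple eigenvalue $v$ with $2\delta<\eu^{-n/(1-v^2)}$. It is open by Lemma \ref{continuity}. On $\mathcal G_n$ we have $(1-v^2)(2\delta)^{1-2s}\geq(2s-1)n$. By \eqref{lower}, the conclusion of the theorem holds on $\bigcap_n\mathcal G_n$.

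It remains to show that each $\mathcal G_n$ is dense. By Proposition \ref{flow line}, it suffices to approximate a rational map. We use the following consequence of \eqref{Fourier}. If the matrices $(\sZ,\sh,\sk)$ converge and the limit of $\sZ$ has no real eigenvalue, then the maps \eqref{rational} converge in $H^\infty$.

First, add to the finite family of the rational map the block
\[
E_v=\C^2,\qquad Z_v=\begin{pmatrix}-\ii/2&\ii\\-\ii&0\end{pmatrix},\qquad h_v(c_1,c_2)=c_1\,a(v,0).
\]
As $v\to1$ we have $k_v\to0$. By \eqref{model}, $\sZ$ tends to a block triangular matrix with no real eigenvalue. This matrix leaves the original space invariant, and the limit of $\sk^*$ takes values in that space. So the new map tends to the original one in $H^\infty$.

Next, fix such a $v$, and replace the added block by two one-dimensional blocks. The first has speed $v$ and $(y,\delta,\theta)=(0,\frac12,0)$. The second has speed $v-\eta$ and $(y,\delta,\theta)=(0,\delta_\eta,\pi)$, where $\sqrt{2\delta_\eta}=\eta/(1-v^2)$. We have
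\[
a(v,\pi)^*(v-\sigma_3)\,a(v,0)=-(1-v^2).
\]
So by \eqref{model}, the $2\times2$ part of $\sZ$ on these two blocks tends to $Z_v$ as $\eta\to0$. The matrices $\sh$ and $\sk$, and the other entries of $\sZ$, also tend to those of the family with the double block. The corresponding maps therefore converge in $H^\infty$. Since $\delta_\eta\to0$ with $v$ fixed, they belong to $\mathcal G_n$ for small $\eta$. Hence $\mathcal G_n$ is dense, and Baire's theorem completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AD} N. Aronszajn and W. F. Donoghue, On exponential representations of analytic functions in the upper half-plane with positive imaginary part, \emph{J. Anal. Math.} 5 (1956/57).

\bibitem{BKL} B. K. Berntson, R. Klabbers and E. Langmann, Multi-solitons of the half-wave maps equation and Calogero--Moser spin-pole dynamics, \emph{J. Phys. A} 53 (2020).

\bibitem{BN} H. Brezis and L. Nirenberg, Degree theory and BMO, I, \emph{Selecta Math.} 1 (1995).

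\bibitem{GaG} L. Gassot and P. G\'erard, Infinite-order multisoliton solutions to the Benjamin--Ono equation and soliton resolution, arXiv:2603.15419.

\bibitem{GGM} L. Gassot, P. G\'erard and P. D. Miller, A proof of the soliton resolution conjecture for the Benjamin--Ono equation, preprint, 2026.

\bibitem{GG12} P. G\'erard and S. Grellier, Invariant tori for the cubic Szeg\H{o} equation, \emph{Invent. Math.} 187 (2012).

\bibitem{GG17} P. G\'erard and S. Grellier, The cubic Szeg\H{o} equation and Hankel operators, \emph{Ast\'erisque} 389 (2017).

\bibitem{GK} P. G\'erard and T. Kappeler, On the integrability of the Benjamin--Ono equation on the torus, \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{GL18} P. G\'erard and E. Lenzmann, A Lax pair structure for the half-wave maps equation, \emph{Lett. Math. Phys.} 108 (2018).

\bibitem{GL25} P. G\'erard and E. Lenzmann, Global well-posedness and soliton resolution for the half-wave maps equation with rational data, arXiv:2412.03351.

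\bibitem{GL26} P. G\'erard and E. Lenzmann, The half-wave maps equation on $\T$: global well-posedness in $H^{1/2}$ and almost periodicity, arXiv:2602.20895.

\bibitem{GP} P. G\'erard and A. Pushnitski, An inverse problem for Hankel operators and turbulent solutions of the cubic Szeg\H{o} equation on the line, \emph{J. Eur. Math. Soc.}

\bibitem{GPT} P. G\'erard, A. Pushnitski and S. Treil, An inverse spectral problem for non-compact Hankel operators with simple spectrum, \emph{J. Anal. Math.} (2024).

\bibitem{Ha} Z. Hani, Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations, \emph{Arch. Ration. Mech. Anal.} 211 (2014).

\bibitem{LS} E. Lenzmann and A. Schikorra, On energy-critical half-wave maps into $\Ss^2$, \emph{Invent. Math.} 213 (2018).

\bibitem{Ma} Y. Matsuno, Integrability, conservation laws and solitons of a many-body dynamical system associated with the half-wave maps equation, arXiv:2111.06658.

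\bibitem{MPT} A. V. Megretskii, V. V. Peller and S. R. Treil, The inverse spectral problem for self-adjoint Hankel operators, \emph{Acta Math.} 174 (1995).

\bibitem{Oh} G. Ohlmann, Scattering of rational solutions to the half-wave maps equation, arXiv:2502.08604.

\bibitem{PT} H.-Y. Pan and S.-F. Tian, Soliton resolution conjecture and soliton gases for the Benjamin--Ono equation with infinite-order multisolitons in the sharp well-posedness space, arXiv:2610.38198.

\bibitem{Po} O. Pocovnicu, Explicit formula for the solution of the Szeg\H{o} equation on the real line and applications, \emph{Discrete Contin. Dyn. Syst.} 31 (2011).

\bibitem{Si} B. Simon, \emph{Orthogonal Polynomials on the Unit Circle, Part 1}, Amer. Math. Soc., 2005.

\bibitem{Su} R. Sun, Complete integrability of the Benjamin--Ono equation on the multi-soliton manifolds, \emph{Comm. Math. Phys.} 383 (2021).

\bibitem{TT} F. Tang and S.-F. Tian, Sharp well-posedness and soliton resolution for the half-wave maps equation in $H^{1/2}_\bullet$, arXiv:2610.36676.

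\bibitem{ZS} T. Zhou and M. Stone, Solitons in a continuous classical Haldane--Shastry spin chain, \emph{Phys. Lett. A} 379 (2015).

\end{thebibliography}

\end{document}
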